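\documentclass{amsart}

\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\aveN}{\frac{1}{N}\sum_{n=1}^N}
\newcommand{\veps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[Averages along $\lfloor n\log n\rfloor$ in $L^1$]{Divergence of ergodic averages along $\lfloor n\log n\rfloor$ in $L^1$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study ergodic averages along $\lfloor h(n)\rfloor$, where $h$ is a smooth function growing only slightly faster than linearly, such as $x\log x$ or $x\log\log x$. We show that these sequences are $L^1$-universally bad, although the sparser sequences $\lfloor n^c\rfloor$ are known to be $L^1$-good for $c$ slightly larger than $1$. This settles the case $c=1$, recorded as open by Daskalakis, Mirek and Wierdl. Divergence persists under all linear weights and under generic polynomial weights.

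For $\lfloor n\log n\rfloor$ we also find the exact integrability threshold: the pointwise ergodic theorem holds in $L\log\log\log L$ and in no larger Orlicz class.
\end{abstract}

\maketitle

\section{Introduction}

Birkhoff's ergodic theorem applies to every integrable function. A central question in its later development is how much of this survives for the averages
\begin{equation}\label{eq:ave}
\aveN T^{k_n}f
\end{equation}
along a subsequence $(k_n)$ of the integers. For $f\in L^p$, $p>1$, almost everywhere convergence holds along polynomials, the primes and many smooth sequences, see Bourgain \cite{B}, Wierdl \cite{W}, Boshernitzan, Wierdl \cite{BW} and Boshernitzan, Kolesnik, Quas, Wierdl \cite{BKQW}. For $p=1$, Rosenblatt and Wierdl \cite{RW} conjectured that convergence fails whenever $k_{n+1}-k_n\to\infty$. The results obtained since then fall into three groups.

\begin{itemize}
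\item
Arithmetic sequences have behaved as conjectured. Buczolich, Mauldin \cite{BuM} proved divergence along the squares, and LaVictoire \cite{LaV} along higher powers and the primes. Buczolich, Eisner \cite{BE} extended the result for the squares to the weights $e(\theta P(n))$ for a residual set of $\theta$. Here $P\in\Z[\cdot]$ and $e(x):=e^{2\pi ix}$.

\item
Specially constructed and random sequences can be very sparse and still good for $L^1$, see Buczolich \cite{Bu}, Christ \cite{Ch}, LaVictoire \cite{LaV2} and Burstein, Catani, Krause \cite{BCK}.

\item
Smooth sequences also refute the conjecture. Urban, Zienkiewicz \cite{UZ} proved convergence in $L^1$ along $\lfloor n^c\rfloor$ for $1<c<1.001$, and Krause, Sun \cite{KS} reached $c<7/6$. Mirek \cite{M} treated $\lfloor n^cL(n)\rfloor$ for $1<c<30/29$ and slowly varying factors $L$ such as
\begin{equation}\label{eq:L}
(\log x)^A,\qquad e^{A(\log x)^B},\qquad \log\cdots\log x\qquad(A>0,\ 0<B<1).
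\end{equation}
\end{itemize}

The last group leaves out the exponent $c=1$, whose basic example is $\lfloor n\log n\rfloor$. This sequence has been known to be good for $p>1$ since Wierdl's thesis, see \cite{BW,BKQW,DMW}. It is denser than all the sequences in that group, so one might expect it to be good for $L^1$ as well. A weak type $(1,1)$ inequality for it is indeed stated by Trojan \cite{Tr}. The recent paper of Daskalakis, Mirek, Wierdl \cite[Section 1.1]{DMW} nevertheless lists the case $c=1$ as open.

In this paper we show that the answer is negative for the whole class. In particular, the inequality stated in \cite{Tr} cannot hold. We have not tried to locate the discrepancy in that paper. Our counterexample is finite and explicit, and Sections \ref{sec:tool} and \ref{sec:claim}, which contain it, use no outside results.

\begin{definition}
Let $(w_n)\subset\C$ be bounded. Following \cite{BE}, we call the pair $((w_n),(k_n))$ \emph{$L^1$-universally bad} if every invertible ergodic system $(X,\mu,T)$ on a nonatomic standard probability space carries some $f\in L^1(X,\mu)$ for which $\aveN w_nT^{k_n}f$ diverges on a set of positive measure. If $w_n\equiv1$, we say this of $(k_n)$ itself.
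\end{definition}

\begin{definition}
A real $C^2$ function $h$ on a half-line is \emph{admissible} if $h'(x)\to\infty$ and $xh''(x)$ is eventually positive and slowly varying, that is, $th''(tx)/h''(x)\to1$ as $x\to\infty$ for every $t>0$.
\end{definition}

Every Hardy field function with $h(x)/x\to\infty$ and $\log h(x)/\log x\to1$ is admissible. Indeed, $h'\to\infty$, the function $g(x)=xh''(x)$ is eventually positive, and $xg'(x)/g(x)$ has a limit in $[-\infty,\infty]$. A negative limit would make $h'$ bounded, and a positive one would force $h(x)\ge x^{1+\veps}$ for some $\veps>0$. So the limit is $0$ and $g$ is slowly varying. This covers $h(x)=xL(x)$ for all $L$ in \eqref{eq:L}.

Finitely many terms have no effect on convergence. We therefore always assume that $h$ is defined on $[1,\infty)$ with $h(1)\ge0$ and $h'\ge1$, so that $\lfloor h(n)\rfloor$ is strictly increasing.

We prove two theorems.

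\begin{thm}\label{thm:main}
Let $h$ be admissible and $k_n:=\lfloor h(n)\rfloor$. For $P\in\Z[\cdot]$ denote by $\mathcal M$ the set of $\theta\in[0,1)$ for which $((e(\theta P(n))),(k_n))$ is $L^1$-universally bad.
\begin{enumerate}
\item[(a)] The sequence $(k_n)$ is $L^1$-universally bad.
\item[(b)] If $\deg P\le1$, then $\mathcal M=[0,1)$.
\item[(c)] For every $P$, the set $\mathcal M$ is residual and contains $\Q\cap[0,1)$.
\end{enumerate}
\end{thm}

\begin{thm}\label{thm:orlicz}
Let $k_n:=\lfloor n\log n\rfloor$, let $\psi:[0,\infty)\to[1,\infty)$ be nondecreasing, and put $a_\psi:=\liminf_{t\to\infty}\psi(t)/\log\log\log t$.
\begin{enumerate}
\item[(a)] If $a_\psi>0$, then the averages \eqref{eq:ave} converge a.e.\ in every probability preserving system for every $f$ with $\int|f|\psi(|f|)\,d\mu<\infty$.
\item[(b)] If $a_\psi=0$, then every invertible ergodic system on a nonatomic standard probability space carries some $f\ge0$ with $\int f\psi(f)\,d\mu<\infty$ for which the averages \eqref{eq:ave} are unbounded a.e.
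\end{enumerate}
\end{thm}

The divergence proof has some features in common with \cite{BE}. There a finite counterexample is stretched along an arithmetic progression, so that it is seen only by times in one residue class, on which the weight is constant. Since finitely many times are involved, the example survives small changes of the parameter, and a weighted Conze principle finishes the argument.

We use that principle and treat polynomial weights in the same way, while our progressions come from the sequence itself. Near time $n$, the sequence $(k_n)$ is close to a progression of difference $h'(n)$. For admissible $h$, this difference changes by a vanishing proportion over a dyadic range of times. There is then enough room to stretch a planar configuration along these progressions, with $h'(n)$ playing the role of a direction. For $h(x)=x^c$ with fixed $c>1$ the room is bounded. The configuration we stretch is a Perron tree, which takes the place of the Buczolich--Mauldin example in \cite{BE}.

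We write $A\lesssim B$ if $A\le CB$ with an absolute constant $C$, and $A\asymp B$ if also $B\lesssim A$.

\section{Main tool}\label{sec:tool}

To each $\omega\in\{0,1\}^J$ attach the line $t\mapsto\sum_j\omega_j2^j(t-t_j)$. For equally spaced $t_j$ these lines form a binary version of the Perron tree, see Keich \cite{Ke}. We take $t_j$ with gaps of size about $1/j$. The lines are then compressed near $t_K$ by a factor of about $K$, which is exactly what is needed to offset the normalisation $1/N$. Part (c) below, a localised form of C\'ordoba's pair count \cite{Co}, shows that the compression is not much stronger than this.

\begin{lemma}\label{lem:tool}
Let $J\ge8$ and $M\ge2^{J+2}$ be integers, and let $s\in C^1[M,JM]$ satisfy $\frac12\le xs'(x)\le2$. For $\omega\in\{0,1\}^J$ put
$$
\pi_m(\omega):=\sum_{j=1}^J\omega_j2^j\big(s(m)-s(jM)\big).
$$
Let $K$ be an integer with $4\le K\le J/2$, and let $W_K:=[KM,2KM)\cap\Z$.
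\begin{enumerate}
\item[(a)] $|\pi_m(\omega)|\le4^J$ for all $m\in W_K$ and all $\omega$.
\item[(b)] For each $m\in W_K$, the numbers $\pi_m(\omega)$ can be covered by at most $25\cdot2^J/K$ intervals of length $1$.
\item[(c)] There are at most $C_12^JK^2M$ triples $(m,\omega,\omega')$ with $m\in W_K$ and $|\pi_m(\omega)-\pi_m(\omega')|\le4$, where $C_1$ is an absolute constant.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $t_j:=s(jM)$. For $M\le x\le y\le JM$ we have
$$
\tfrac12\log(y/x)\le s(y)-s(x)\le2\log(y/x).
$$
Hence $|\pi_m(\omega)|\le2^{J+2}\log J\le4^J$, which is (a).

For (b), let $l:=\lfloor m/M\rfloor\ge K$. If $1\le j\le l$ and $i:=l+1-j$, then $ij\ge l$, and so
$$
0\le s(m)-t_j\le2\log\frac{l+1}{j}\le\frac{2i}{j}\le\frac{2i^2}{l}.
$$
The terms with $j\le l$ therefore contribute to $\pi_m(\omega)$ an amount between $0$ and
$$
\frac{2^{l+2}}{l}\sum_{i\ge1}i^22^{-i}=\frac{24\cdot2^l}{l}.
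$$
There are $2^{J-l}$ choices for the remaining digits. Thus $2^{J-l}(24\cdot2^l/l+1)\le25\cdot2^J/K$ unit intervals suffice.

For (c), the triples with $\omega=\omega'$ number $2^JKM$. Let $\omega\ne\omega'$, and let $j$ be the largest index at which they differ. Suppose first that $j>4K$. Since $t_K\le s(m)\le t_{2K}$, we have $0\le t_i-s(m)\le t_{j-1}-s(m)$ for $2K\le i<j$, and $|t_i-s(m)|\le2\log(2K)$ for $i<2K$. Consequently
\begin{align*}
|\pi_m(\omega)-\pi_m(\omega')|
&\ge2^j(t_j-s(m))-\sum_{i<j}2^i|t_i-s(m)|\\
&\ge2^j(t_j-t_{j-1})-2^{2K+1}\log(2K)\\
&\ge\frac{2^{4K}}{8K}-2^{2K+1}\log(2K)>4.
\end{align*}
Here we used $t_j-t_{j-1}\ge1/(2j)$ and $K\ge4$.

So only pairs with $j\le4K$ occur. For such a pair, $D:=\sum_i(\omega_i-\omega_i')2^i$ satisfies $0<|D|<\min(2^{4K+1},2^{J+1})$, and $\omega$ and $D$ determine $\omega'$. As a function of $m$, the difference $\pi_m(\omega)-\pi_m(\omega')$ equals $Ds(m)$ plus a constant, and $s'\ge1/(4KM)$ on $[KM,2KM]$. It therefore lies in $[-4,4]$ for at most $1+32KM/|D|$ values of $m$. Summing over $D$ gives at most
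$$
2^{J+2}+64KM\big(1+\log2^{4K+1}\big)\lesssim K^2M
$$
triples for each $\omega$.
\end{proof}

\section{Weighted Conze principle}

We need two ways of passing from the integers to a given system. The first is the weighted form, due to Buczolich and Eisner, of a principle of Conze \cite{Cz}.

\begin{thm}[{\cite[Section 3]{BE}}]\label{thm:conze}
Let $(w_n)$ be bounded and let $(k_n)$ be strictly increasing. The pair $((w_n),(k_n))$ is $L^1$-universally bad if and only if there is no constant $C<\infty$ such that
\begin{equation}\label{eq:weak}
\mu\Big(\sup_N\Big|\aveN w_nT^{k_n}f\Big|>\lambda\Big)\le\frac C\lambda\|f\|_1
\end{equation}
for all probability preserving systems, all $f\in L^1$ and all $\lambda>0$.
\end{thm}

For functions on $\Z$ we write
$$
A_Nf(x):=\aveN w_nf(x+k_n).
$$
Suppose that for every $C$ there are a finitely supported $f$, a finite set $B\subset\Z$, and $\lambda>0$, $N_1\in\N$ with
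\begin{equation}\label{eq:finite}
\max_{N\le N_1}|A_Nf|>\lambda\ \text{ on }B,\qquad\lambda|B|>C\|f\|_{\ell^1}.
\end{equation}
Regarding $f$ as a function on a sufficiently large cyclic group $\Z_\tau$, we see that \eqref{eq:weak} fails for every $C$. So the pair is $L^1$-universally bad.

The second way is a version for Orlicz classes, proved by the random translation argument of Sawyer \cite{Sa}.

\begin{lemma}\label{lem:transfer}
Let $w_n\equiv1$ and $\Phi(t):=t\psi(t)$, where $\psi\ge1$ is nondecreasing. Suppose that for every $i\in\N$ there are a finitely supported $g:\Z\to\N\cup\{0\}$, a finite nonempty set $B$ and $N_1\in\N$ such that
$$
\max_{N\le N_1}A_Ng>i\ \text{ on }B,\qquad\sum_x\Phi(g(x))\le4^{-i}|B|.
$$
Then every invertible ergodic system on a nonatomic standard probability space carries some $F\ge0$ with $\int\Phi(F)\,d\mu<\infty$ and $\sup_N\aveN T^{k_n}F=\infty$ a.e.
\end{lemma}

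\begin{proof}
Fix $i$. Take $\tau\ge2^ik_{N_1}$ larger than the diameter of $B\cup\supp g$, and regard $g$ and $B$ as living on $\Z_\tau$. A given point is missed by $\lceil i\tau/|B|\rceil$ independent uniform translates of $B$ with probability at most $e^{-i}$. We can thus fix translates which leave at most $e^{-i}\tau$ points uncovered. Let $g_i$ be the pointwise maximum of the corresponding translates of $g$. The mean of $\Phi(g_i)$ is at most $2i4^{-i}$, and $\max_{N\le N_1}A_Ng_i>i$ at every covered point.

Choose a Rokhlin tower of height $\tau$ whose complement has measure less than $2^{-i}$. Let $F_i:=g_i(l)$ on its $l$-th level, $0\le l<\tau$, and $F_i:=0$ elsewhere. Then $\int\Phi(F_i)\,d\mu\le2i4^{-i}$. Discarding the complement, the uncovered levels and the top $k_{N_1}$ levels, we get $\sup_N\aveN T^{k_n}F_i>i$ off a set of measure at most $3\cdot2^{-i}$.

Since $\mu(F_i\ne0)\le\int\Phi(F_i)\,d\mu$, at almost every point only finitely many $F_i$ are nonzero. So $F:=\sup_iF_i$ satisfies $\Phi(F)\le\sum_i\Phi(F_i)$ a.e., and the Borel--Cantelli lemma completes the proof.
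\end{proof}

\section{Reduction}

All our divergence results follow from one finite statement.

\begin{thm}\label{thm:claim}
Let $h\in C^2[1,\infty)$ satisfy $h(1)\ge0$ and $h'\ge1$, and let $k_n:=\lfloor h(n)\rfloor$. Let $|w_n|=1$ and $w_{n+b}=\zeta w_n$ for all $n$, with some $b\in\N$ and $\zeta\in\C$. Let $\kappa,M\in\N$ with $h''(M)>0$, and put
$$
J:=2^{\kappa+2},\qquad\Delta:=Mh''(M),\qquad R:=b\lceil4/\Delta\rceil,\qquad\rho:=R\Delta.
$$
Assume that
\begin{enumerate}
\item[(i)] $\Delta/2\le xh''(x)\le2\Delta$ for $M\le x\le2JM$,
\item[(ii)] $M\ge4^{J+2}R$,
\item[(iii)] $h'(M)\ge4^{J+2}\rho$.
\end{enumerate}
Then there are a finitely supported $f$ with $|f|\le2^J$ and a finite nonempty $B\subset\Z$ such that
$$
\max_{N\le2JM}|A_Nf|>\frac1{600M}\ \text{ on }B,\qquad|B|\ge c_0\kappa M\|f\|_{\ell^1},
$$
where $c_0>0$ is absolute. If $\zeta=1$, the values of $f$ are nonnegative integers.
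\end{thm}

\begin{proof}[Proof of Theorem \ref{thm:main} based on Theorem \ref{thm:claim}]
Let $h$ be admissible and fix $\kappa$ and $b$. We use two standard facts about a slowly varying function $g$, see \cite[Chapter 1]{BGT}: $g(tx)/g(x)\to1$ locally uniformly in $t$, and $xg(x)\to\infty$. For $g(x)=xh''(x)$, the first gives (i) for large $M$. The second gives $M\Delta\to\infty$, and hence (ii), because $R\le b(1+4/\Delta)$. For every $A>1$ and large $M$ we also have
$$
h'(M)\ge\int_{M/A}^Mh''(x)\,dx\ge\tfrac12\Delta\log A.
$$
Thus $\Delta/h'(M)\to0$. Since $h'(M)\to\infty$ and $\rho\le b(\Delta+4)$, condition (iii) holds for large $M$ as well.

As $\kappa$ is arbitrary, \eqref{eq:finite} can be achieved for every $C$ whenever $w_{n+b}=\zeta w_n$. For $w_n=e(\theta P(n))$ this relation holds with $b=1$ if $\deg P\le1$. It holds with $\zeta=1$ if $\theta$ is rational with denominator $b$. This proves (a), (b) and the statement about rationals in (c).

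For the rest of (c) we argue as in \cite{BE}. Let $O_C$ be the set of $\theta\in[0,1)$ for which \eqref{eq:finite} holds with some $f,B,\lambda,N_1$. For fixed data, \eqref{eq:finite} consists of finitely many strict inequalities between continuous functions of $\theta$. So $O_C$ is open, and it contains the rationals. Hence $\bigcap_{C\in\N}O_C$ is a dense $G_\delta$ set, and it is contained in $\mathcal M$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:orlicz}(b) based on Theorem \ref{thm:claim}]
For $h(x)=x\log x$, $w_n\equiv1$ and $b=1$ we have $\Delta=1$ and $R=\rho=4$. Conditions (i)--(iii) hold with $M=M_\kappa:=\lceil\exp(4^{J+3})\rceil$, and $\log\log\log M_\kappa^3\lesssim\kappa$. If $M_\kappa^3\le t<M_{\kappa+1}^3$, then
$$
\frac{\psi(M_\kappa^3)}{\kappa}\lesssim\frac{\psi(t)}{\log\log\log t}.
$$
So $a_\psi=0$ implies $\liminf_\kappa\psi(M_\kappa^3)/\kappa=0$.

Given $i$, put $g:=600iMf$. Then $\max_{N\le2JM}A_Ng>i$ on $B$. For large $\kappa$ we have $g\le M^3$, and therefore
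$$
\sum_xg(x)\psi(g(x))\le\frac{600\,i\,\psi(M_\kappa^3)}{c_0\kappa}\,|B|.
$$
For suitable $\kappa$ the right side is at most $4^{-i}|B|$, and Lemma \ref{lem:transfer} applies.
\end{proof}

\begin{remark}\label{rem:nc}
Let $h(x)=x^c$ with $c>1$, and let $b=1$. For large $M$ we have $R=1$ and $h'(M)/\rho=1/(c-1)$, so (i)--(iii) hold as soon as $4^{J+2}\le1/(c-1)$. Hence the weak type $(1,1)$ constant of $\lfloor n^c\rfloor$, which is finite by \cite{UZ}, grows at least like $\log\log\frac1{c-1}$ as $c\downarrow1$.
\end{remark}

\section{Proof of Theorem \ref{thm:claim}}\label{sec:claim}

\begin{proof}[Proof of Theorem \ref{thm:claim}]
By (i) and (ii), Lemma \ref{lem:tool} applies to $s:=h'/\Delta$. We use it for the $\kappa$ values $K=4,8,\ldots,J/2$, whose windows $W_K$ are disjoint. Note that $\rho\ge4$.

\medskip

\underline{Construction of $f$.}

For $\omega\in\{0,1\}^J$ define
$$
u(\omega):=R\sum_{j=1}^J\omega_j2^j,\qquad
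d(\omega):=\Big\lfloor R\sum_{j=1}^J\omega_j2^jh'(jM)\Big\rfloor.
$$
Each $u(\omega)$ is a multiple of $b$, and $0\le u(\omega)\le2^{J+1}R\le M$. Let $Q:=\lceil\rho\rceil\le2\rho$ and $I:=\{1,\ldots,Q\}$, and set
$$
f:=\sum_\omega\zeta^{-u(\omega)/b}\,\one_{d(\omega)+I}.
$$
Since $|\zeta|=1$, we have $|f|\le2^J$ and $\|f\|_{\ell^1}\le2^JQ$.

For $m\in W_K$ consider the integers
$$
\Pi_m(\omega):=k_{m+u(\omega)}-k_m-d(\omega).
$$
By Taylor's formula, (i) and (ii),
$$
\big|h(m+u(\omega))-h(m)-u(\omega)h'(m)\big|\le\frac{4^{J+1}R^2\Delta}{M}\le\frac\rho4.
$$
The integer parts cause a further error of at most $2\le\rho/2$. Hence
\begin{equation}\label{eq:approx}
|\Pi_m(\omega)-\rho\,\pi_m(\omega)|\le\rho.
\end{equation}
Define
$$
G_m(z):=\#\{\omega:\ z+\Pi_m(\omega)\in I\},\qquad z\in\Z.
$$
By \eqref{eq:approx} and Lemma \ref{lem:tool}(a),
\begin{equation}\label{eq:size}
|\Pi_m(\omega)|\le(4^J+1)\rho,\qquad\text{and}\qquad|z|\le(4^J+3)\rho\ \text{ whenever }G_m(z)\ne0.
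\end{equation}

\medskip

\underline{Computation of the averages.}

By (i) and (iii),
\begin{equation}\label{eq:gap}
k_{n+1}-k_n>h'(M)-1\ge15\cdot4^J\rho\qquad(M\le n<2JM).
\end{equation}
Let $m\in W_K$, $G_m(z)\ne0$ and $x:=z-k_m$. Fix $\omega$ and put $n_0:=m+u(\omega)$, so that $4M\le n_0\le3KM<2JM$. For every $n$,
$$
x+k_n-d(\omega)=z+\Pi_m(\omega)+(k_n-k_{n_0}).
$$
If $n\ne n_0$, then \eqref{eq:size}, \eqref{eq:gap} and the monotonicity of $(k_n)$ show that this number exceeds $2\rho\ge Q$ in absolute value. So $x+k_n$ can belong to $d(\omega)+I$ only for $n=n_0$, and it does so exactly when $z+\Pi_m(\omega)\in I$.

Thus all times that contribute at $x$ are congruent to $m$ modulo $b$. For them $w_{n_0}\zeta^{-u(\omega)/b}=w_m$, independently of $\omega$. We obtain
\begin{equation}\label{eq:identity}
A_{3KM}f(z-k_m)=\frac{w_m\,G_m(z)}{3KM}.
\end{equation}

\medskip

\underline{Construction of $B$.}

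Let
$$
Z_K:=\{(m,z):\ m\in W_K,\ G_m(z)>K/200\},\qquad
B:=\bigcup_K\{z-k_m:\ (m,z)\in Z_K\}.
$$
By \eqref{eq:identity}, $\max_{N\le2JM}|A_Nf|>1/(600M)$ on $B$. By \eqref{eq:size} and \eqref{eq:gap}, different pairs $(m,z)$ give different points $z-k_m$, so $|B|=\sum_K|Z_K|$.

It remains to bound $|Z_K|$ from below. Clearly $\sum_zG_m(z)=2^JQ$. By Lemma \ref{lem:tool}(b) and \eqref{eq:approx}, the numbers $\Pi_m(\omega)$ lie in at most $25\cdot2^J/K$ intervals of length $3\rho$. Each of these accounts for at most $3\rho+Q\le4Q$ points of $\supp G_m$, so
$$
|\supp G_m|\le100\cdot2^JQ/K.
$$
The points with $G_m(z)\le K/200$ therefore carry at most half of $\sum_zG_m(z)$. Summing over $m\in W_K$,
\begin{equation}\label{eq:first}
\sum_{(m,z)\in Z_K}G_m(z)\ge\tfrac12KM\,2^JQ.
\end{equation}

If $\omega$ and $\omega'$ are both counted by $G_m(z)$, then $|\Pi_m(\omega)-\Pi_m(\omega')|<Q$, and \eqref{eq:approx} gives $|\pi_m(\omega)-\pi_m(\omega')|\le4$. Each triple $(m,\omega,\omega')$ is counted for at most $Q$ values of $z$. Lemma \ref{lem:tool}(c) now yields
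\begin{equation}\label{eq:second}
\sum_{m\in W_K}\sum_zG_m(z)^2\le C_1Q\,2^JK^2M.
\end{equation}
By \eqref{eq:first}, \eqref{eq:second} and the Cauchy--Schwarz inequality, $|Z_K|\ge M2^JQ/(4C_1)$. Adding the $\kappa$ windows gives
$$
|B|\ge\frac{\kappa M2^JQ}{4C_1}\ge\frac{\kappa M}{4C_1}\|f\|_{\ell^1}.\qedhere
$$
\end{proof}

\section{Proof of Theorem \ref{thm:orlicz}(a)}

In this section $h(x)=x\log x$ and $\Phi(t):=t\log\log\log(t+e^{e^e})$. Put
$$
\alpha_j:=2^{-j}\sum_{2^j\le n<2^{j+1}}\delta_{k_n},\qquad\Sigma_j:=\{k_n:\ n<2^{j+1}\},
$$
and write $g(S):=\sum_{x\in S}g(x)$. We will prove the following inequality.

\begin{thm}\label{thm:max}
There is an absolute constant $C$ such that every finitely supported $f\ge0$ on $\Z$ satisfies
$$
\Big|\Big\{\sup_{j\ge0}\alpha_j*f>C\Big\}\Big|\le C\sum_x\Phi(f(x)).
$$
\end{thm}

\begin{proof}[Proof of Theorem \ref{thm:orlicz}(a) based on Theorem \ref{thm:max}]
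Up to reflection, the unweighted maximal function $\sup_NA_Nf$ is at most $2\sup_j\alpha_j*f$. Apply Theorem \ref{thm:max} to long pieces of orbits and integrate, as in Calder\'on's transference principle \cite{Ca}. In every system this gives
$$
\mu\Big(\sup_N\aveN T^{k_n}|f|>2C\veps\Big)\le C\int\Phi(|f|/\veps)\,d\mu\qquad(\veps>0).
$$
If $a_\psi>0$ and $|f|\psi(|f|)$ is integrable, then so is $\Phi(|f|/\veps)$. With $f$ replaced by $f\one_{\{|f|>t\}}$, the right side therefore tends to $0$ as $t\to\infty$. The averages of the bounded function $f\one_{\{|f|\le t\}}$ converge a.e., because $\lfloor n\log n\rfloor$ is good for $L^2$ \cite{BW,BKQW}. Hence the averages of $f$ converge a.e.
\end{proof}

The proof of Theorem \ref{thm:max} follows the scheme of Seeger, Tao, Wright \cite{STW}. Each piece of $f$ is assigned a critical scale. Smaller scales are absorbed in an exceptional set, a few larger ones are estimated in $\ell^1$, and the remaining ones in $\ell^2$.

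\medskip

\underline{A majorant for $\alpha_j$.}

Let $j\ge j_0$, where $j_0$ is a large absolute constant, and put
$$
N:=2^j,\qquad Y:=jN,\qquad q:=\log N,\qquad D:=\lfloor q/10\rfloor,\qquad V:=[h(N/2),h(2N)].
$$
Let $\varphi:=h^{-1}$ and $\ell:=1/\varphi'=1+\log\varphi$. The length of $V$ is $\asymp Y$. On $V$ we have
\begin{equation}\label{eq:phi}
q\le\ell\le q+2,\qquad\ell'\asymp\frac1Y,\qquad-\varphi''=\frac1{\ell^3\varphi}\asymp\frac1{j^2Y},
\end{equation}
and $\varphi''$ is monotone.

Let $F(t)=\sum_{|r|<D}c_re(rt)$, $c_r:=1-|r|/D$, be the Fej\'er kernel. It is nonnegative, and $F(t)\gtrsim D$ if $\|t\|\le1/(2D)$, where $\|t\|:=\dist(t,\Z)$. For $N\le n<2N$ we have $k_n\in V$ and $|\varphi(k_n)-n|\le1/q$. Hence, as functions on $\Z$,
\begin{equation}\label{eq:major}
\alpha_j\lesssim\nu_j+\sigma_j,\qquad\text{where}\quad
\nu_j:=\frac{\one_V}{Y},\quad\sigma_j:=\frac{\one_V}{Y}\,(F\circ\varphi-1).
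\end{equation}

For integers $1\le H\le2j$ let
$$
\Lambda_H:=\{y\in\Z:\ |y-aq|\le H\text{ for some }a\in\Z\text{ with }|a|\le H\}.
$$
Call $g\ge0$ \emph{$\beta$-light at scale $j$} if $g(z+\Lambda_H)\le\beta NH$ for all $z\in\Z$ and all such $H$, and $g(I)\le\beta Y$ for every set $I$ of $j^4$ consecutive integers.

\begin{lemma}\label{lem:l2}
If $g$ is $\beta$-light at scale $j$, then $\|\sigma_j*g\|_{\ell^2}^2\lesssim\beta(\log j)\|g\|_{\ell^1}$.
\end{lemma}

\begin{proof}
Let $\Gamma(y):=\sum_x\sigma_j(x+y)\sigma_j(x)$, which vanishes unless $|y|\lesssim Y$. It suffices to prove that
\begin{equation}\label{eq:schur}
\sum_y|\Gamma(y)|\,g(z+y)\lesssim\beta\log j\qquad(z\in\Z).
\end{equation}
We have
$$
\Gamma(y)=\frac1{Y^2}\sum_{0<|r|,|r'|<D}c_rc_{r'}\sum_{x\in V\cap(V-y)}e(\phi(x)),\qquad\phi(x):=r\varphi(x+y)-r'\varphi(x).
$$
We use the first derivative test in the following form. If $\lambda\le|\phi'|\le1/2$ on an interval and $\phi'$ has total variation $v$ there, then $|\sum e(\phi(x))|\lesssim\lambda^{-1}+v\lambda^{-2}$. This follows by summation by parts from the identity
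$$
e(\phi(x))=\frac{e(\phi(x+1))-e(\phi(x))}{e(\phi(x+1)-\phi(x))-1}.
$$

Let $r\ne r'$. By \eqref{eq:phi}, $|\phi'-(r-r')/q|\le4D/q^2\le2/(5q)$, and likewise $v\le2/(5q)$. So the inner sum is $O(j)$, and these terms contribute $O(j^3/Y^2)$ to $\Gamma(y)$.

Let $r=r'$ and $y\ne0$. Then $\phi'$ is monotone, $|\phi'|\le1/2$ and $|\phi'|\asymp|ry|/(j^2Y)$. So the inner sum is $O(j^2Y/|ry|)$.

Altogether $|\Gamma(y)|\lesssim j^3/(Y|y|)$ for $y\ne0$. Cutting the range $|y|>j^4$ into intervals of length $j^4$, we see that it contributes to \eqref{eq:schur} at most a constant times
$$
\frac{j^3}{Y}\sum_{1\le i\lesssim Y}\frac{\beta Y}{ij^4}\lesssim\beta.
$$

Now let $|y|\le j^4$. We sum the terms $r=r'$ using
$$
0\le\sum_{|r|<D}c_r^2e(rt)=(F*F)(t)\lesssim\frac{D}{(1+D\|t\|)^2}.
$$
By \eqref{eq:phi}, $\varphi(x+y)-\varphi(x)$ differs from $y/\ell(x')$ by $O(j^8/Y)$ for all $x'\in V$ with $|x'-x|\le1$. This error is smaller than $1/D$. We may thus replace the sum over $x$ by an integral and take $\ell$ as the variable of integration. This gives
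$$
|\Gamma(y)|\lesssim\frac1Y+\frac{\gamma(y)}N,\qquad
\gamma(y):=\int_q^{q+2}\frac{d\ell}{(1+\dist(y,\ell\Z))^2}.
$$
If $|y|\ge q^2$, then $y/\ell$ runs through an interval of length $\asymp|y|/q^2\ge1$, and this substitution shows that $\gamma(y)\lesssim1/j$. So the range $q^2\le|y|\le j^4$ and the term $1/Y$ contribute $O(\beta)$ to \eqref{eq:schur}.

If $|y|<q^2$, then the multiple $a\ell$ nearest to $y$ has $|a|\le q+1$. Divide these $a$ into the class $|a|\le1$, for which we put $H=1$, and the classes $H/2<|a|\le H$ with $H=2,4,8,\ldots\le2j$. In each class
$$
\int_q^{q+2}\frac{d\ell}{(1+|y-a\ell|)^2}\lesssim\frac1H\Big(1+\frac{|y-aq|}H\Big)^{-2},
$$
as one sees by treating $|y-aq|\le4H$ and $|y-aq|>4H$ separately. The intervals $[aq-H,aq+H]$ have bounded overlap, since $H\lesssim q$. Therefore each class contributes to \eqref{eq:schur} at most a constant times
$$
\frac1{NH}\sum_{t\in\Z}\frac{g(z+tH+\Lambda_H)}{(1+|t|)^2}\lesssim\beta.
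$$
There are $O(\log j)$ classes, which proves \eqref{eq:schur}.
\end{proof}

\begin{lemma}\label{lem:light}
Let $0\le i\le j$, and suppose that $g\ge0$ satisfies $g(S)\le|S+\Sigma_i|$ for every finite $S\subset\Z$. Then $g$ is $\beta$-light at scale $j$ with $\beta\lesssim(1+j-i)^42^{i-j}$.
\end{lemma}

\begin{proof}
We use the bound $j^4\lesssim(1+j-i)^42^i$ twice. First, if $I$ consists of $j^4$ consecutive integers, then
$$
|I+\Sigma_i|\le j^4+h(2^{i+1})\lesssim(1+j-i)^42^ij.
$$

Next let $2H<n<2^{i+1}$, and let $y\in\Lambda_H$ with $|y-aq|\le H$ and $|a|\le H$. Put $n':=n+a$, so that $n/2\le n'\le2n$. By the mean value theorem,
$$
|k_n+y-k_{n'}|\lesssim H\big(1+|\log(N/n')|\big).
$$
Summing over $n'\le2^{i+2}$, we see that these $n$ produce $O((1+j-i)2^iH)$ points of $\Lambda_H+\Sigma_i$. The indices $n\le2H$ produce at most $2H(2H+1)^2\lesssim j^2H$ further points. Hence $|\Lambda_H+\Sigma_i|\lesssim(1+j-i)^42^iH$.
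\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:max}]
The scales $j<j_0$ are handled by Markov's inequality, so let $j\ge j_0$.

\medskip

\underline{Construction of the sets $U_i$.}

We remove points from $\supp f$ in stages $i$, starting from an $i$ with $2^{i/2}\ge\max f$ and descending to $i=j_0$. At stage $i$, as long as the remaining part of $\{f>2^{i/2}\}$ contains a set $S$ with $f(S)>|S+\Sigma_i|$, we remove such a set. Let $U_i$ be the set of all points removed at stage $i$, and let $U_{j_0-1}$ be what is left of $\supp f$ at the end. The sets $U_i$ partition $\supp f$, and
$$
\mathcal E:=\bigcup_{i\ge j_0}(U_i+\Sigma_i)\qquad\text{satisfies}\qquad|\mathcal E|\le\|f\|_{\ell^1}.
$$
Put $g_{j,i}:=f\one_{U_i\cap\{f>2^{j/2}\}}$. If $i\ge j$, then $\alpha_j*g_{j,i}$ is supported in $\mathcal E$. If $i<j$, then every subset of $\supp g_{j,i}$ was still eligible for removal when stage $i+1$ ended. Hence
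\begin{equation}\label{eq:stop}
g_{j,i}(S)\le|S+\Sigma_{i+1}|\qquad\text{for all finite }S\subset\Z\text{ and }i<j.
\end{equation}

\medskip

\underline{Splitting of $f$ at scale $j$.}

Let $p(j):=\lceil4\log_2\log j\rceil$ and
$$
f_j^{\rm low}:=f\one_{\{f\le2^{j/2}\}},\qquad
f_j^{\rm near}:=\sum_{0<j-i\le p(j)}g_{j,i},\qquad
f_j^{\rm far}:=\sum_{j-i>p(j)}g_{j,i}.
$$
By \eqref{eq:major}, outside $\mathcal E$ we have
\begin{equation}\label{eq:split}
\alpha_j*f\lesssim\nu_j*f+\alpha_j*f_j^{\rm near}+|\sigma_j*f_j^{\rm low}|+|\sigma_j*f_j^{\rm far}|.
\end{equation}
The first term is dominated by the Hardy--Littlewood maximal function of $f$, which is of weak type $(1,1)$.

For the second term, a point $x\in U_i$ belongs to $\supp f_j^{\rm near}$ only if $j<2\log_2f(x)$ and $i<j\le i+p(j)$. As $p$ is nondecreasing, this happens for $O(\log\log\log(f(x)+e^{e^e}))$ values of $j$. Thus
$$
\sum_j\|\alpha_j*f_j^{\rm near}\|_{\ell^1}\lesssim\sum_x\Phi(f(x)).
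$$

For the third term, $|\Lambda_H|\le(2H+1)^2$ shows that $f_j^{\rm low}$ is $O(j^32^{-j/2})$-light at scale $j$. By Lemma \ref{lem:l2},
$$
\sum_j\|\sigma_j*f_j^{\rm low}\|_{\ell^2}^2\lesssim\|f\|_{\ell^1}.
$$

For the last term, let $j-i>p(j)$, so that $\log j\le2^{(j-i)/4}$. By \eqref{eq:stop} and Lemmas \ref{lem:light} and \ref{lem:l2},
$$
\|\sigma_j*g_{j,i}\|_{\ell^2}^2\lesssim(j-i)^42^{i-j}(\log j)f(U_i)\lesssim2^{(i-j)/2}f(U_i).
$$
The Cauchy--Schwarz inequality with the weights $2^{(j-i)/4}$ gives
$$
\sum_j\|\sigma_j*f_j^{\rm far}\|_{\ell^2}^2\lesssim\sum_i\sum_{j>i}2^{(i-j)/4}f(U_i)\lesssim\|f\|_{\ell^1}.
$$

By these estimates and Chebyshev's inequality, all four terms in \eqref{eq:split} are at most $1$ for every $j\ge j_0$, except on a set of size $O(\sum_x\Phi(f(x)))$. Since $|\mathcal E|\le\|f\|_{\ell^1}\le\sum_x\Phi(f(x))$, the theorem follows.
\end{proof}

\section{Further questions}

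Our results leave the following open.
\begin{itemize}
\item[1)] What is the exact Orlicz class for other admissible functions, for instance $x\log\log x$?
\item[2)] For $\deg P\ge2$, can the set $\mathcal M$ in Theorem \ref{thm:main} be a proper subset of $[0,1)$?
\item[3)] Is the lower bound in Remark \ref{rem:nc} of the correct order?
\end{itemize}

\end{document}
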